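\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\tw}{\operatorname{tw}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\col}{\textsc{3-Coloring}}
\newcommand{\lcol}{\textsc{List 3-Coloring}}
\newcommand{\mwis}{\textsc{MWIS}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Excluding a Grid and a Pohoata--Davies Grid:\\ a Complexity Dichotomy for Induced Minors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Gartland and Lokshtanov conjectured that \textsc{Maximum Weight Independent Set} and \lcol{} are polynomial-time solvable on every class excluding a planar induced minor. Both parts were recently refuted, which raised the question of where hardness begins. We answer it for coloring, over all classes closed under induced minors. If such a class contains every grid or every Pohoata--Davies grid, then \col{} is NP-hard on it. Otherwise, \lcol{} and \textsc{Maximum Weight Independent Set} can both be solved on it in time $2^{2^{O(\log^{1-\varepsilon} n)}}=2^{n^{o(1)}}$ for some $\varepsilon>0$.

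No sparsity is assumed, and the algorithm only needs subdivided walls, their line graphs, and arrays to be excluded as induced subgraphs. Under the Exponential-Time Hypothesis, the form of the running time is best possible for \col.
\end{abstract}

\section{Introduction}

In this paper, we determine the induced-minor-closed classes on which \col{} is NP-hard, assuming the Exponential-Time Hypothesis (ETH)~\cite{IP}. For minor-closed classes the answer is classical. A class that contains every grid contains every planar graph, so the problem is NP-hard on it~\cite{GJS}. A class that misses a grid has bounded treewidth~\cite{RS}, so the problem is polynomial-time solvable on it.

The same picture was expected for induced minors. Dallard, Milani\v{c}, and \v{S}torgel~\cite{DMS} asked whether \textsc{Maximum Weight Independent Set} (\mwis) is polynomial-time solvable on every class excluding a planar induced minor. Gartland and Lokshtanov~\cite{Gartland} conjectured this for both \mwis{} and \lcol. Bonnet and Chang~\cite{BC} refuted the conjecture for independent sets. Czy\.zewska, Masa\v{r}\'ik, Pilipczuk, and Rz\k{a}\.zewski~\cite{CMPR} refuted it for \col, and asked for which planar graphs hardness holds.

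On the structural side, Bonnet, Duhamel, and Hickingbotham~\cite{BDH} classified the forests whose exclusion as an induced minor bounds the treewidth of $K_{t,t}$-subgraph-free graphs. Two constructions account for their negative cases: the death stars~\cite{Bonamy} and the Pohoata--Davies grids~\cite{Pohoata,Davies}. The $k\times k$ \emph{Pohoata--Davies grid} consists of $k$ disjoint $k$-vertex paths and $k$ further vertices, the $i$-th of which is adjacent to the $i$-th vertex of every path. We show that this is the only obstruction that has to be added to the grid, whether or not the graphs are sparse.

\begin{theorem}\label{thm:main}
Let $\mathcal C$ be a graph class closed under induced minors.
\begin{enumerate}
\item If $\mathcal C$ contains every grid or every Pohoata--Davies grid, then \col{} is NP-hard on $\mathcal C$.
\item Otherwise, there is $\varepsilon>0$ such that \lcol{} and \mwis{} can be solved on the $n$-vertex graphs of $\mathcal C$ in time $2^{2^{O(\log^{1-\varepsilon} n)}}$.
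\end{enumerate}
\end{theorem}

We call $\mathcal C$ \emph{hard} in the first case and \emph{easy} in the second. The running time above is $2^{n^{o(1)}}$, which no NP-hard problem admits under ETH. This settles the case of one excluded graph.

\begin{corollary}
Assume ETH, and let $H$ be a graph. Then \col{} is NP-hard on $H$-induced-minor-free graphs if and only if $H$ is non-planar or is not an induced minor of any Pohoata--Davies grid.
\end{corollary}

The algorithm works in greater generality. A \emph{$k$-array}~\cite{XII} consists of $k$ disjoint paths and $k$ further vertices, its \emph{centers}, such that every path can be cut into $k$ consecutive subpaths, the $i$-th of which contains a neighbor of the $i$-th center and of no other center. Every edge lies in one of the paths or joins a center to a path. Contracting the subpaths gives the $k\times k$ Pohoata--Davies grid. We write $\Gamma_r$ for the $r\times r$ grid.

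\begin{theorem}\label{thm:alg}
For every $r\geq2$ there is an integer $c_r$ such that, for every $k\geq 2$, \lcol{} and \mwis{} can be solved in time $2^{2^{O(\log^{1-\varepsilon} n)}}$, where $\varepsilon=1/(2k+c_r)$, on the graphs with no $\Gamma_r$ induced minor and no induced $k$-array.
\end{theorem}

A graph with a large grid as an induced minor has an induced subgraph that is a subdivision of a large wall or the line graph of one~\cite{AAKST}. So Theorem~\ref{thm:alg} applies to every hereditary class that excludes, for some $k$, the subdivisions of the $k\times k$ wall, their line graphs, and the $k$-arrays. Cliques and bicliques need not be excluded.

The doubly exponential running time is not an artifact of the proof.

\begin{theorem}\label{thm:eth}
Assume ETH. For every $\delta\in(0,1)$ there is $k=O(1/\delta)$ such that \col{} cannot be solved in time $2^{2^{O(\log^{1-\delta}n)}}$ on the graphs with no $\Gamma_{10}$ induced minor and no induced $k$-array. These graphs all belong to one easy class.
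\end{theorem}

Thus, under ETH and for fixed $r\geq10$, the best $\varepsilon$ for coloring in Theorem~\ref{thm:alg} is $\Theta(1/k)$. In particular, some easy classes admit no quasi-polynomial algorithm for \col.

The closest earlier result is due to Chudnovsky, Codsi, E~S, and Lokshtanov~\cite{CCEL}, building on~\cite{CCFL}. They show that graphs excluding a wall and a biclique as induced minors have tree-independence number $2^{O(\log^{1-\varepsilon}n)}$, and derive running times of the same form as ours, for a wider range of problems. Their classes are easy, since the $k\times k$ Pohoata--Davies grid has $K_{k,k}$ as an induced minor. Their parameter cannot reach further, because $K_{n,n}$ has tree-independence number $n$.

Some easy classes that contain all bicliques were handled by branching, in quasi-polynomial time. Examples are the graphs with no long induced path~\cite{GL,PPR}, the graphs with no long induced cycle~\cite{GLPPR}, and, for independent sets, the graphs without many pairwise anticomplete models of a planar minor~\cite{CRT}. Those algorithms are faster than ours where they apply. Our hardness results concern coloring only, and the exact border for \mwis{} remains open.

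\subsection{Proof Outline}

In Section~\ref{sec:hard} we encode a formula in a Pohoata--Davies grid, with one path per clause. If the paths visit the high-degree vertices in a suitably folded order, all large arrays disappear at a quasi-polynomial cost in size. This gives Theorem~\ref{thm:eth}.

In Section~\ref{sec:sparse} we show that, when grids and arrays are excluded, many pairwise anticomplete paths cannot each touch many members of a comparably small family of well-separated connected sets.

In Section~\ref{sec:easy} we define a game whose length bounds the exponent of a simple branching algorithm. To split the graph, the player who branches first collects many balanced separators with small overlap, each made of a few connected sets of small radius. These separators define a metric in which two large sets are far apart, so that many anticomplete slabs lie between them. By Section~\ref{sec:sparse}, some small slab is crossed by few pairwise anticomplete paths. He cuts that slab by playing the game on it recursively.

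Two ingredients come from the algorithms for graphs with no long induced path: the potential of Pilipczuk, Pilipczuk, and Rz\k{a}\.zewski~\cite{PPR}, and the layered sets of Gartland and Lokshtanov~\cite{GL}.

\section{Preliminaries}\label{sec:prelim}

We write $[i,j]$ for the set of integers from $i$ to $j$, and $[i]$ for $[1,i]$. Logarithms are in base~2. Throughout, $n\geq4$ is an upper bound on the number of vertices. Constants hidden in $O(\cdot)$ may depend on the excluded grid and array. We ignore factors polynomial in the bit length of the weights.

\subsection{Standard definitions and notation}

A nonempty vertex set is \emph{connected} if it induces a connected graph, and its \emph{radius} is the radius of that graph. Two vertex sets \emph{touch} if they intersect or are joined by an edge. Otherwise they are \emph{anticomplete}. We identify a vertex, or a path, with its vertex set. A \emph{ball of radius $\rho$} is the set of vertices at distance at most $\rho$ from a given vertex.

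A graph $H$ is an \emph{induced minor} of $G$ if $G$ has disjoint connected \emph{branch sets} $(X_u)_{u\in V(H)}$ such that $X_u$ and $X_v$ touch exactly when $uv\in E(H)$. Every planar graph is an induced minor of a grid. In \lcol, every vertex has a list contained in $\{1,2,3\}$, and one asks for a proper coloring from these lists.

We use two standard facts on treewidth.
\begin{itemize}
\item[(T1)] For any nonnegative vertex weights, one can delete $O(\tw(G)+1)$ vertices so that every component has at most $1/8$ of the total weight.
\item[(T2)] Let $X_1,\dots,X_q,Y_1,\dots,Y_q$ be connected sets such that every $X_i$ intersects every $Y_j$. If every vertex lies in at most $y$ sets $X_i$ and at most $y$ sets $Y_j$, then $\tw(G)\geq q/y-1$. Indeed, the sets $X_i\cup Y_j$ form a bramble of order at least $q/y$.
\end{itemize}

\subsection{Excluding a grid}

We rely on three known results. The first strengthens theorems of~\cite{Korhonen,BHKM}.

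\begin{lemma}[{\cite[Theorem 1.6]{HIMW}}]\label{lem:degree}
For every planar graph $H$ there is an integer $c$ such that every $H$-induced-minor-free graph of maximum degree $\Delta$ has treewidth at most $\Delta^c$.
\end{lemma}

\begin{lemma}[\cite{CC}]\label{lem:grid}
There is a constant $c$ such that, for every $q\geq2$, every graph of treewidth at least $q^c$ has $\Gamma_q$ as a minor.
\end{lemma}

\begin{lemma}[\cite{GH,BBCD}]\label{lem:biclique}
For every graph $H$ there is $c$ such that, for every $s\geq2$, every graph of average degree at least $s^c$ contains $K_{s,s}$ as a subgraph or a subdivision of $H$ as an induced subgraph.
\end{lemma}

The next observation lets us build induced minors from overlapping sets.

\begin{lemma}\label{lem:touch}
Let $H$ be a graph. Suppose that $G$ has connected sets $X_u$ for $u\in V(H)$ and $X_e$ for $e\in E(H)$, and that the touching pairs among them are exactly the pairs $X_u,X_e$ with $u\in e$. Then $H$ is an induced minor of $G$.
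\end{lemma}

\begin{proof}
For each edge $e=uv$, take a shortest path from $X_u$ to $X_v$ with interior in $X_e$. Its interior is nonempty and disjoint from $X_u\cup X_v$. Add it to $X_u$. The resulting sets are branch sets for $H$.
\end{proof}

\begin{lemma}\label{lem:sep}
For every $r$ there are integers $D=O(\log^2n)$ and $q=\log^{O(1)}n$ with the following property. In every $\Gamma_r$-induced-minor-free graph $G$ with at most $n$ vertices, there are at most $q$ connected sets of radius at most $D$ whose deletion leaves components with at most $|V(G)|/8$ vertices each.
\end{lemma}

\begin{proof}
Let $\rho:=\lceil\log n\rceil+1$. There is a partition of $V(G)$ into connected parts of radius $O(\rho\log n)$ such that every ball of radius $\rho$ meets at most $y=O(\log n)$ parts~\cite{MPX,Filtser}. We recall why. Draw independent exponential variables $\xi_x$ of mean $\rho$ for $x\in V(G)$, and put $u$ in the part of the vertex $x$ that maximizes $\xi_x-\dist(x,u)$. This part contains a shortest path from $x$ to $u$, of length at most $\xi_x$. If the part of $x$ meets the ball of radius $\rho$ around $u$, then $\xi_x-\dist(x,u)$ is within $2\rho$ of the maximum. By memorylessness, the probability that $j$ values are that close to the maximum is at most $(1-e^{-2})^{j-1}$. A union bound gives the partition.

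Let $Q$ be obtained by contracting the parts. By (T1) and Lemma~\ref{lem:grid}, it suffices to show that if $Q$ has a $\Gamma_\ell$ minor, then $\ell\leq\log^{O(1)}n$. Lift the minor to $G$, so that its branch sets are unions of parts, and pick a root in each branch set. For every edge $e$ of $\Gamma_\ell$, let $P_e$ be a path between the two corresponding roots inside the two branch sets. Every ball of radius $\rho$ meets at most $4y$ of these paths.

Give each vertex $u$ the cost $2^{\dist(u,P_e)}$, and let $P'_e$ be a cheapest path with the same ends as $P_e$. It is induced and costs at most $n$, so it stays within distance $\rho-1$ of $P_e$. Hence every vertex touches at most $4y$ of the paths $P'_e$. Moreover, no vertex $x$ has five neighbors on $P'_e$. Indeed, the three middle ones would each cost at least half as much as $x$, and a shortcut through $x$ would be cheaper.

The union of the paths $P'_e$ therefore induces a graph of maximum degree at most $16y$. Applying (T2) to the unions of the paths $P'_e$ along the rows and the columns of $\Gamma_\ell$, this graph has treewidth at least $\ell/(4y)-1$. We conclude by Lemma~\ref{lem:degree}.
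\end{proof}

\subsection{Frames and alignments}

An \emph{$(N,K)$-frame} consists of $N$ pairwise anticomplete induced paths, the \emph{rows}, and $K$ pairwise anticomplete connected sets $C_1,\dots,C_K$, the \emph{columns}. We require that every row can be cut into $K$ consecutive subpaths, the $i$-th of which touches $C_i$ and no other column. Columns may intersect rows. Discarding rows or columns leaves a frame.

\begin{lemma}\label{lem:frame}
For every $r$ there is $b$ such that for every $k\geq2$ there is $N$ with the following property. Every $\Gamma_r$-induced-minor-free graph with an $(N,k+b^2)$-frame has an induced $k$-array.
\end{lemma}

\begin{proof}
Let $b:=3^c+2$, with $c$ given by Lemma~\ref{lem:degree} for $\Gamma_r$. For a column $C$ and a set $\mathcal R$ of at least two rows, consider three properties.
\begin{itemize}
\item[(a)] Some vertex of $C$ touches every row of $\mathcal R$.
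\item[(b)] For any two rows of $\mathcal R$, some vertex of $C$ touches both, and no other row of $\mathcal R$.
\item[(c)] Every vertex of $C$ touches at most one row of $\mathcal R$.
\end{itemize}
Each property passes to subsets of $\mathcal R$. Note that a vertex touching two rows lies on no row.

We claim that, for every $z\geq2$, every large enough set of rows contains $z$ rows for which one of the properties holds. We may assume that no vertex of $C$ touches $z$ rows. By Ramsey's theorem, there are $z$ rows satisfying (c), or there are $z^4+3$ rows any two of which are touched by a common vertex of $C$. In the latter case, fix such a witness for each pair, and choose $z$ of these rows at random. The expected number of triples of chosen rows in which the witness of the first two touches the third is at most $z^3\cdot z/(z^4+1)<1$. So some choice satisfies (b).

If $N$ is large enough, applying the claim to each column in turn leaves $\max(k,b)$ rows for which every column satisfies (a), (b), or (c). If $k$ columns satisfy (a), we have an induced $k$-array. Suppose not, and keep $b$ rows and $b(b-1)$ columns that satisfy (b) or (c).

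A \emph{link} is a connected subset of a column that is disjoint from the rows and touches exactly two of them. For any partition of the rows into two nonempty classes, every remaining column $C$ has a link between the classes. This is clear under (b). Under (c), take a shortest path in $C$ from a vertex touching the first class to a vertex touching the second. Its internal vertices touch no row. Its ends lie on no row, as otherwise the next vertex on the path would touch that row too.

Split the columns into $b$ consecutive groups of $b-1$. In each group, greedily choose one link per column so that the links form a spanning tree on the rows. Contract each chosen link and each of the $b(b-1)$ subpaths of each row, and delete all other vertices. The resulting induced minor has maximum degree at most~3. Applying (T2) to the $b$ rows and the $b$ groups, it has treewidth at least $b-1>3^c$, a contradiction.
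\end{proof}

Consider a finite sequence of sets of \emph{letters}. Letters $x_1,\dots,x_K$ are \emph{aligned} in an interval $I$ of positions if each of them occurs in $I$ and, within $I$, every position containing $x_i$ is strictly before every position containing $x_{i+1}$. We then say that the sequence has an \emph{alignment} of size $K$. A sequence of letters is treated as a sequence of singletons. This notion comes from~\cite{XVI}, where zigzag sequences with no alignment of size~4 are constructed.

\section{Hard Classes}\label{sec:hard}

A \emph{walk over $[a,b]$} is a sequence of elements of $[a,b]$ that starts with $a$, ends with $b$, and whose consecutive terms differ by exactly~1. Let $\varphi$ be a 3-CNF formula on variables $x_1,\dots,x_\nu$, and let $w$ be a walk over $[3\nu]$. We associate the pair $(3i-2,3i-1)$ with the literal $x_i$, and the pair $(3i-1,3i)$ with $\neg x_i$. The graph $G(\varphi,w)$ is built as follows.
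\begin{itemize}
\item There are \emph{stars} $y_1,\dots,y_{3\nu}$, and a vertex $g$ adjacent to all of them.
\item For each $i\in[\nu]$ there is an edge $u_iv_i$, where $u_i$ is adjacent to $y_{3i-2}$ and $y_{3i-1}$, and $v_i$ is adjacent to $y_{3i-1}$ and $y_{3i}$.
\item For each clause $C$, replace every term $j$ of $w$ by the pair $(j,j)$. For each literal of $C$, with pair $(j,j+1)$, choose one step of $w$ from $j$ to $j+1$ and insert that pair there. Add a path $P_C$ with one vertex for each term of the resulting sequence, a vertex with term $j$ being adjacent to $y_j$. Make both ends of $P_C$ adjacent to $g$.
\end{itemize}

\begin{lemma}\label{lem:red}
The graph $G(\varphi,w)$ is 3-colorable if and only if $\varphi$ is satisfiable.
\end{lemma}

\begin{proof}
Give color 3 to $g$, and colors from $\{1,2\}$ to the stars. Call a literal \emph{true} if the two stars of its pair have different colors. The coloring extends to $u_iv_i$ if and only if $x_i$ and $\neg x_i$ are not both true. Every truth assignment arises from some coloring of the stars. So it remains to show that the coloring extends to $P_C=z_1\cdots z_{2\ell}$ if and only if $C$ has a true literal.

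Each $z_i$ has exactly one available color other than 3, and the ends of $P_C$ cannot take color~3. In a proper extension, let $i$ be the least even index such that $z_i$ is not colored~3. Then $z_{i-1}$ is not colored 3 either, so the stars of $z_{i-1}$ and $z_i$ have different colors. Hence these two vertices come from the pair of a true literal of $C$. Conversely, given such a pair $z_{i-1},z_i$, color $z_j$ with 3 for even $j<i$ and for odd $j>i$. Give every other vertex its available color in $\{1,2\}$.
\end{proof}

\begin{lemma}\label{lem:np}
\col{} is NP-hard on the induced minors of Pohoata--Davies grids.
\end{lemma}

\begin{proof}
Take $w=(1,2,\dots,3\nu)$. We find $G(\varphi,w)$ in a large Pohoata--Davies grid, using its first $12\nu+2$ columns. Here the $i$-th column consists of the $i$-th vertex of every path and the \emph{hub} adjacent to these vertices. Assign the first and last of these columns to $g$, and the others, in consecutive groups of four, to $y_1,\dots,y_{3\nu}$. Each of the following items uses its own path of the grid.
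\begin{itemize}
\item The branch set of $g$ consists of its two hubs and a subpath across all $12\nu+2$ columns.
\item The branch set of $y_j$ consists of its four hubs and a subpath across its four columns.
\item For $u_iv_i$, the vertex $u_i$ takes the last column of $y_{3i-2}$ and the first two of $y_{3i-1}$. The vertex $v_i$ takes the next three columns.
\item For $P_C$, the four columns of $y_j$ are shared, in order, among the at most four vertices with term $j$. The two ends of $P_C$ also take the columns of $g$.
\end{itemize}
These branch sets have exactly the required adjacencies. We conclude by Lemma~\ref{lem:red}.
\end{proof}

To prove Theorem~\ref{thm:eth}, we need short walks with no large alignment.

\begin{lemma}\label{lem:walk}
Fix an integer $h\geq1$. For every $m\geq2$, a walk over $[m]$ with no alignment of size $2h+5$ can be computed in time $2^{O(\log^{1+1/h}m)}$.
\end{lemma}

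\begin{proof}
Let $\alpha(w)$ be the largest size of an alignment of a walk $w$. Let $\pi(w)$ and $\sigma(w)$ be the largest sizes when the interval is required to be a prefix, respectively a suffix. Letters aligned in a prefix are increasing, because first occurrences come in increasing order.

A \emph{fold} of $w$ is a walk $w\circ\psi$, where $\psi$ is a walk over the positions of $w$. Letters aligned in an interval $I$ of the fold are aligned, in some order, in the interval $\psi(I)$ of $w$. Indeed, if one of them occurs between two occurrences of another in $\psi(I)$, then the same happens in $I$. So folding does not increase $\alpha$, $\pi$, or $\sigma$.

Let $J:=\lceil\log m\rceil$ and $b:=\lceil J^{1/h}\rceil+1$, so that $J$ has at most $h$ digits in base $b$. For $j\in[J]$, let $j^*$ be obtained from $j$ by replacing its last nonzero digit with zero. We define walks $w_j$ over $[0,2^j]$, starting from $w_0:=(0,1)$.
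\begin{itemize}
\item Let $u_j$ be $w_{j-1}$ followed by a shifted copy of $w_{j-1}$, the two sharing one term.
\item Obtain $u'_j$ from $u_j$ as follows. At the first visit of each multiple of $2^{j^*}$ strictly between $0$ and $2^j$, retrace $u_j$ back to its start, and then forward again to the same position.
\item Obtain $w_j$ from $u'_j$ by the mirror image of this operation, which exchanges the two ends of the walk and exchanges $x$ with $2^j-x$.
\end{itemize}
By induction, $u_j$, $u'_j$, and $w_j$ are folds of the concatenation of $2^{j-j^*}$ shifted copies of $w_{j^*}$.

We claim that $\pi(u'_j)\leq1+\pi(w_{j^*})$. Let $x_1<\dots<x_K$ be aligned in a prefix of $u'_j$, with $K\geq2$. No multiple $\mu$ of $2^{j^*}$ satisfies $x_2\leq\mu<x_K$, since otherwise $u'_j$ would visit $x_2$ and return to $0$ before reaching $x_K$. So $x_2,\dots,x_K$ lie in $[\mu+1,\mu+2^{j^*}]$ for some multiple $\mu$ of $2^{j^*}$. These letters are aligned in a prefix of the concatenation. Cutting that prefix at the first occurrence of $x_K$ aligns them in a prefix of a single copy of $w_{j^*}$. This proves the claim.

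Hence $\pi(w_j)\leq1+\pi(w_{j^*})$, and symmetrically $\sigma(w_j)\leq1+\sigma(w_{j^*})$. Both values are therefore at most $h+2$. Splitting an alignment of $u_j$ between the two copies, we get by induction
\[
\alpha(w_j)\leq\alpha(u_j)\leq\max\bigl(\alpha(w_{j-1}),\ \sigma(w_{j-1})+\pi(w_{j-1})\bigr)\leq2h+4 .
\]

The walk $w_j$ is at most $8\cdot4^{j-j^*}$ times longer than $w_{j-1}$. For each digit position $e$, at most $J/b^e$ values $j$ have their last nonzero digit there, and they satisfy $j-j^*<b^{e+1}$. So $\sum_j(j-j^*)\leq hJb$, and $w_J$ has length $2^{O(J^{1+1/h})}$. Stop $w_J$ at its first visit of $m-1$, and add 1 to every term.
\end{proof}

\begin{lemma}\label{lem:excl}
The graph $G(\varphi,w)$ has no $\Gamma_{10}$ induced minor. If $k\geq4$ and $w$ has no alignment of size $k$, then $G(\varphi,w)$ has no induced $(k+1)$-array.
\end{lemma}

\begin{proof}
It suffices to show that $G':=G(\varphi,w)-g$ has no $\Gamma_5$ induced minor and no induced $k$-array. Give \emph{level} $j$ to $y_j$ and to the path vertices with term $j$, and give level $3i-1$ to $u_i$ and $v_i$. Adjacent vertices have levels differing by at most~1, and every vertex of level $j$ touches $y_j$. Hence:
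\begin{itemize}
\item[($*$)] A connected set of $G'$ with a vertex of level at most $j$ and a vertex of level at least $j$ touches $y_j$.
\end{itemize}

For the grid we argue as in~\cite{BDH,BC}. Three corner squares of a $\Gamma_5$ induced minor give three pairwise anticomplete connected sets, any two of which lie in a connected set anticomplete to the third. Each of them contains a cycle, and hence a star. The middle one of these three stars contradicts $(*)$.

Now consider an induced $k$-array of $G'$. Its centers have degree at least 4, so they are stars. Let $y_a$ and $y_b$ be its lowest and highest centers. Each of its paths has a vertex of level at most $a+1$ and a vertex of level at least $b-1$. By $(*)$, and since the paths are pairwise anticomplete, none of them contains a star of level strictly between $a$ and $b$. For the same reason, at most one contains a star above $b$, and at most one contains a star below $a$. So one of the paths contains no star. It has neighbors of at least four stars, so it is a subpath of some $P_C$. This gives an alignment of size $k$ in $w$, a contradiction.
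\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:eth}]
Let $h:=\lceil1/\delta\rceil$ and $k:=2h+6$. Given $\varphi$, take $w$ from Lemma~\ref{lem:walk} with $m=3\nu$. By Lemma~\ref{lem:excl}, $G(\varphi,w)$ has no $\Gamma_{10}$ induced minor and no induced $k$-array. Its number $n$ of vertices satisfies $\log n=O(\log^{1+\delta}\nu)$, so $\log^{1-\delta}n=o(\log\nu)$. By Lemma~\ref{lem:red}, an algorithm as in the statement would solve \textsc{3-SAT} in time $2^{\nu^{o(1)}}$, contradicting ETH.

For the last assertion, by Lemma~\ref{lem:frame} it suffices to find an $(N,N)$-frame in any graph with the $3N\times3N$ Pohoata--Davies grid as an induced minor. For $i\in[N]$, let $X_{i,1},\dots,X_{i,3N}$ be the branch sets of its $i$-th path. As the $i$-th row, take a shortest path among those that visit these sets in order and stay in their union. This path is induced. As the $j$-th column, take the union of the sets $X_{i,3j-1}$ and the branch set of their common neighbor.
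\end{proof}

\section{Anticomplete Paths Touch Few Columns}\label{sec:sparse}

From now on, $G$ has at most $n$ vertices, no $\Gamma_r$ induced minor, and no induced $k$-array. With $b$ and $N$ as in Lemma~\ref{lem:frame}, we set
\[
K:=k+b^2,\qquad \lambda:=\log^{1-1/K}n .
\]
Thus $G$ has no $(N,K)$-frame. We start with a converse to Lemma~\ref{lem:walk}.

\begin{lemma}\label{lem:word}
A sequence of at most $n$ sets, each of size at most $p$, with no alignment of size $K$ contains at most $p\cdot2^{O(\lambda)}$ distinct letters.
\end{lemma}

\begin{proof}
Let $t:=\lceil\log^{1/K}n\rceil$, and let $d(I)$ be the number of distinct letters in an interval $I$. Choose an interval $I_0$ maximizing $d(I_0)/|I_0|^{1/t}$, and set $m:=d(I_0)$. The whole sequence has at most $m\cdot n^{1/t}\leq m\cdot2^\lambda$ letters. As $(t+1)^{K-1}=O(\lambda)$, it suffices to find an alignment of size $K$ when $m\geq p\cdot2^{5(t+1)^{K-1}}$.

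Let $e_0:=0$ and $e_{i+1}:=e_i+t(e_i+3)+2$. By induction, $e_i+5\leq5(t+1)^i$. We build intervals $I_0\supseteq\dots\supseteq I_{K-1}$ and sets of letters $X_0\supseteq\dots\supseteq X_{K-1}$ such that $|X_i|\geq m/2^{e_i}$, and every letter of $X_i$ has its first occurrence within $I_0$ in $I_i$. The set $X_0$ consists of all the letters of $I_0$.

Given $I_i$ and $X_i$ with $i<K-1$, let $S:=2^{t(e_i+3)}$ and $a:=|X_i|/(4S)$. Then $a\geq m/2^{e_{i+1}}\geq p$. Going from left to right, we can therefore cut $2S$ consecutive blocks from $I_i$, each containing the first occurrences of at least $a$ and fewer than $2a$ letters of $X_i$. Let $I_{i+1}$ be the shortest of the last $S$ blocks. Let $X_{i+1}$ be the set of letters of $X_i$ that first occur in it. By the choice of $I_0$,
\[
d(I_{i+1})\leq m/S^{1/t}=m/2^{e_i+3}<|X_i|/4 .
\]
The first $S$ blocks contain at least $aS=|X_i|/4$ letters of $X_i$. So one of these letters, which we call $x_{i+1}$, does not occur in $I_{i+1}$.

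Finally, choose any $x_K\in X_{K-1}$. Consider the interval from the start of $I_0$ to the end of $I_{K-1}$. In it, $x_{i+1}$ occurs only from the start of $I_i$ until just before $I_{i+1}$, and $x_K$ occurs only in $I_{K-1}$. So $x_1,\dots,x_K$ are aligned.
\end{proof}

\begin{lemma}\label{lem:few}
For all positive integers $p$ and $D$ there is $\Theta=(2pD)^{O(1)}\,2^{O(\lambda)}$ with the following property. Let $\mathcal R$ be a family of pairwise anticomplete induced paths of $G$, and let $C_1,\dots,C_\ell$ be connected sets of radius at most $D$. Suppose that
\begin{itemize}
\item every vertex of a path of $\mathcal R$ touches at most $p$ of the sets $C_1,\dots,C_\ell$, and
\item for each $j$, every vertex of $C_j$ touches at most $p$ of the sets $C_1,\dots,C_{j-1}$.
\end{itemize}
Then at most $\Theta\,(|\mathcal R|+\ell)$ pairs $(P,j)$, with $P\in\mathcal R$, are such that $P$ touches $C_j$.
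\end{lemma}

\begin{proof}
We first make the sets anticomplete. Fix a central vertex of each $C_j$. For each touching pair $(P,j)$, fix a path $Q_{P,j}$ in $C_j$, with at most $D+1$ vertices, from the central vertex to a vertex touching $P$. It touches at most $p(D+1)$ of the sets $C_i$ with $i<j$.

Select each index independently with probability $\gamma:=1/(2p(D+1))$. Call the pair $(P,j)$ \emph{good} if $j$ is selected and $Q_{P,j}$ touches no $C_i$ with $i<j$ selected. This has probability at least $\gamma/2$. Fix an outcome in which at least a $\gamma/2$ fraction of the pairs are good. Let $C'_j$ be the union of the paths $Q_{P,j}$ over the good pairs $(P,j)$. The nonempty sets $C'_j$ are connected and pairwise anticomplete.

Let $J$ be the bipartite graph between $\mathcal R$ and these sets, in which adjacency means touching. Every good pair gives an edge of $J$. By Lemma~\ref{lem:touch}, $J$ has no induced subdivision of the graph obtained from $\Gamma_r$ by subdividing each edge once.

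Let $M=p\cdot2^{O(\lambda)}$ be an integer exceeding the bound of Lemma~\ref{lem:word}, and let $s:=NM^K$. Suppose that $J$ contains $K_{s,s}$, and keep $M$ of its sets $C'_j$. Along each of its $s$ paths, record which kept sets are touched by each vertex. By Lemma~\ref{lem:word}, each of these sequences has an alignment of size $K$. At least $N$ paths yield the same ordered $K$-tuple of sets. The corresponding subpaths form an $(N,K)$-frame with these sets, which is impossible.

By Lemma~\ref{lem:biclique}, the average degree of $J$ is thus $s^{O(1)}$. The number of touching pairs is at most $(2/\gamma)\,|E(J)|$, and the lemma follows.
\end{proof}

\section{Easy Classes}\label{sec:easy}

A \emph{position} $L$ gives each vertex a list $L(u)\subseteq\{1,2,3\}$ of size 0, 2, or 3. Its \emph{support} is the set of vertices with a nonempty list, and $L$ is \emph{connected} if its support is. We write $L'\leq L$ if $L'(u)\subseteq L(u)$ for all $u$. A \emph{move} of $L$ is a pair $(v,c)$ with $c\in L(v)$. The position $L/(v,c)$ is obtained by emptying $L(v)$, removing $c$ from the lists of the neighbors of $v$, and then emptying all lists of size~1.

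Two players, Robber and Cop, play the following game. In each round, from a position $L$, Robber chooses a connected position $L'\leq L$, and Cop chooses a move $(v,c)$ of $L'$. The new position is $L'/(v,c)$. The game ends when the support is empty. Robber wants it to last, and Cop wants it to end. The \emph{rank} $\rk(L)$ is the number of rounds under optimal play. The rank of a graph is that of the position in which all lists are $\{1,2,3\}$. Three facts are immediate.
\begin{itemize}
\item[(R1)] If $L'\leq L$, then $\rk(L')\leq\rk(L)$.
\item[(R2)] Every connected position $L$ has a move with $\rk(L/(v,c))<\rk(L)$.
\item[(R3)] The rank of $L$ is the largest rank of its restrictions to the components of its support.
\end{itemize}

\begin{lemma}\label{lem:algo}
\lcol{} and \mwis{} can be solved in time $n^{O(\rk(G)+1)}$.
\end{lemma}

\begin{proof}
We \emph{normalize} a list-coloring instance by repeatedly deleting a vertex with a list $\{c\}$ and removing $c$ from the lists of its neighbors. If a remaining list is empty, the answer is negative. Otherwise we obtain a position.

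The procedure $\mathrm{Solve}(L,j)$ either returns the correct answer or fails. It treats each component of the support separately, so suppose that $L$ is connected. If $j=0$, it fails. Otherwise, for every move $(v,c)$, it runs $\mathrm{Solve}(\cdot,j-1)$ on the normalized instance in which $v$ gets color $c$. If all these calls fail, it fails. Otherwise it picks one move whose call succeeded, runs $\mathrm{Solve}(\cdot,j)$ on the normalized instance in which $c$ is removed from $L(v)$, and combines the two answers.

The instance in which $v$ gets color $c$ is at most $L/(v,c)$. So by (R1) and (R2), the procedure does not fail when $j\geq\rk(L)$. One call leads to at most $3n$ connected instances with the same $j$, since each of them removes a color from a list. Each of them makes at most $3n$ calls with $j-1$. The running time is thus $n^{O(j+1)}$, and we try $j=0,1,2,\dots$ in turn.

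For \mwis, give the list $\{1,2\}$ to every undecided vertex. Passing to $L/(v,c)$ then deletes $v$ and its neighbors, which is the branch where $v$ is in the solution. The other branch deletes $v$. The same procedure applies.
\end{proof}

The algorithm finds good moves by itself, so Cop's strategies need not be efficient. The properties of positions considered below hold for the empty position and pass to smaller positions. We say that Cop \emph{forces} such a property in $t$ rounds if he can ensure that it holds after $t$ rounds. He has two basic strategies. The first adapts the potential of~\cite{PPR}.

\begin{lemma}\label{lem:disperse}
Let $W\subseteq V(G)$, and let $D$ and $s$ be positive integers. From any position, Cop forces in $O(s^2D^2\log n)$ rounds that every connected subset of the support with radius at most $D$ contains at most $|W|/s$ vertices of $W$.
\end{lemma}

\begin{proof}
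In a position $L$, the \emph{weight} of a path $P$ is $\prod_{u\in P}|L(u)|$. For $x,y\in W$, let $T(x,y)$ be the total weight of the paths from $x$ to $y$ with at most $2D+1$ vertices. The potential
\[
\Phi:=\sum_{(x,y)\in W^2}\ln\bigl(1+T(x,y)\bigr)
\]
is nonnegative, is $O(|W|^2D\log n)$, and never increases during the game.

Suppose that the position $L$ chosen by Robber violates the property. Then there is $W'\subseteq W$ with $|W'|>|W|/s$ such that $T(x,y)\geq1$ for all $x,y\in W'$. Define a \emph{random path} by choosing $(x,y)\in W'^2$ uniformly, and then choosing a path counted by $T(x,y)$ with probability proportional to its weight.

Let $F$ be obtained from $\Gamma_r$ by subdividing each edge twice, and let $f:=|E(F)|$. We claim that two independent random paths touch with probability at least $1/f^2$. Map the vertices of $F$ to $W'$ uniformly and independently. For each edge of $F$, independently choose a path between the images of its ends, as above. Two disjoint edges of $F$ receive independent random paths. If the claim fails, then in some outcome all pairs of disjoint edges receive anticomplete paths. For $u\in V(\Gamma_r)$, let $X_u$ be the union of the paths of the edges of $F$ at $u$. For $e\in E(\Gamma_r)$, let $X_e$ be the path of the middle edge of $e$. Lemma~\ref{lem:touch} then gives a $\Gamma_r$ induced minor, a contradiction.

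Consequently, some vertex $v$ of the support touches the random path with probability at least $1/(f^2(2D+1))$. Any two nonempty lists intersect. So there is $c\in L(v)$ such that, with probability at least $\gamma:=1/(3f^2(2D+1))$, the random path has a vertex that touches $v$ and has $c$ in its list. Cop plays $(v,c)$, which multiplies the weight of every such path by at most $2/3$.

Let $\phi(x,y)$ be the probability of this event given the ends $(x,y)$. As $T(x,y)\geq1$, the quantity $1+T(x,y)$ is multiplied by at most $1-\phi(x,y)/6$. So $\Phi$ drops by at least $\gamma|W'|^2/6\geq\gamma|W|^2/(6s^2)$. This can happen only $O(s^2D^2\log n)$ times.
\end{proof}

\begin{lemma}\label{lem:kill}
Let $Y\subseteq V(G)$, and let $\mathcal S$ be a family of connected subsets of $Y$ with no $Z$ pairwise anticomplete members. From any position, Cop forces in $Z\cdot\rk(G[Y])+1$ rounds that the support contains no member of $\mathcal S$.
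\end{lemma}

\begin{proof}
Suppose that the support $U$ of the position chosen by Robber contains a member of $\mathcal S$. Let $X$ be the component of $G[U\cap Y]$ that contains it. Cop plays the move given by (R2) for the restriction of the position to $X$, and we label $X$ with the rank of this restriction. The label lies in $[\rk(G[Y])]$.

A component used in a later round is either anticomplete to $X$ or contained in $X$. In the second case it has a smaller label, by (R1). So components with the same label are pairwise anticomplete. Each contains a member of $\mathcal S$, so each label is used fewer than $Z$ times.
\end{proof}

We now fix the parameters. Let $D$ and $q$ be given by Lemma~\ref{lem:sep}, let $h:=\lfloor\log n\rfloor+1$ and $p:=qh$, and let $\Theta$ be given by Lemma~\ref{lem:few} for $p$ and $D$. Set
\[
Z:=2p+\lceil\Theta\,(1+16p)\rceil,\qquad R:=\Bigl\lceil2^{\sqrt{\lambda\log n}}\Bigr\rceil,\qquad m:=16RZh .
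\]
Note that $Z=2^{O(\lambda)}$. For real $x\geq0$, let $f(x)$ be the largest rank of an induced subgraph of $G$ with at most $x$ vertices.

\begin{lemma}\label{lem:split}
Let $1\leq x\leq n$. From a position whose support has at most $x$ vertices, Cop forces in $m^{O(1)}+Z\cdot f(x/R)$ rounds that every component of the support has at most $15x/16$ vertices.
\end{lemma}

\begin{proof}
\textbf{Step 1: collecting separators.}
Cop plays $m$ stages, in each of which some vertices are \emph{marked}. As in~\cite{GL}, let $W_i$ be the set of vertices marked in at least $i$ stages so far. In particular, $W_0=V(G)$.

In stage $j$, Cop applies Lemma~\ref{lem:disperse} to each of $W_0,\dots,W_{h-1}$ in turn, with radius $D+1$ and $s:=2mq$. Let $U_j$ be the support after these rounds. By Lemma~\ref{lem:sep}, there are at most $q$ connected subsets of $U_j$ of radius at most $D$, with union $S_j$, such that every component of $G[U_j]-S_j$ has at most $x/8$ vertices. We call them the \emph{columns} of stage $j$, and we mark the vertices of $U_j$ that touch them. The $m$ stages take $m^{O(1)}$ rounds, since $D$, $q$, and $h$ are at most $m^{O(1)}$.

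The vertices of $U_j$ that touch a given column of stage $j$ form a connected set of radius at most $D+1$. So each stage adds at most $|W_i|/(2m)$ vertices to $W_{i+1}$. As $W_i$ only grows, at the end $|W_{i+1}|\leq|W_i|/2$ for all $i<h$, and $W_h$ is empty. Since $U_1\supseteq\dots\supseteq U_m$, it follows that
\begin{equation}\label{eq:ply}
\text{every vertex of $U_j$ touches at most $p$ columns of stages $1,\dots,j$.}
\end{equation}
Let $U:=U_m$. We may assume that $|U|>x/2$, as otherwise we are done.

\medskip
\textbf{Step 2: two large sets that are far apart.}
Let $\widehat G$ be the graph on $U$ in which two vertices are adjacent if they lie in a connected subset of $U$ that touches at most $Z$ columns. By~\eqref{eq:ply}, and as $Z\geq2p$, every edge of $G[U]$ is an edge of $\widehat G$. In this step, distances and balls are taken in $\widehat G$.

Every ball of radius $8Rh=m/(2Z)$ has at most $x/4$ vertices. Indeed, let $u$ be its center and $v$ any of its vertices. Then $u$ and $v$ lie in a connected subset of $U$ that touches at most $m/2$ columns. So for at least $m/2$ indices $j$, they are in the same component of $G[U_j]-S_j$. Each index $j$ accounts for at most $x/8$ vertices $v$, and the bound follows by double counting.

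We now use the usual ball-growing argument. Start with $A:=\emptyset$ and $B:=U$. While $|A|<x/16$, pick $u\in B$, and let $B_i$ be the set of vertices of $B$ at distance at most $8Ri$ from $u$. As $2^h>n$, some $i<h$ satisfies $|B_{i+1}|\leq2|B_i|$. Add $B_i$ to $A$, and remove $B_{i+1}$ from $B$.

Before each iteration, at most $2|A|<x/8$ vertices have been removed from $B$. The last iteration removes at most $x/4$ more. So in the end $|A|\geq x/16$ and $|B|\geq x/8$, and the distance between $A$ and $B$ exceeds $8R$.

\medskip
\textbf{Step 3: a small and narrow slab.}
Let $\Lambda_i$ be the set of vertices at distance exactly $i$ from $A$ in $\widehat G$. For $j\in[0,2R-1]$, the $j$-th \emph{slab} is $Y_j:=\Lambda_{4j}\cup\Lambda_{4j+1}\cup\Lambda_{4j+2}$. A \emph{crossing} of $Y_j$ is an induced path of $G[Y_j]$ from $\Lambda_{4j}$ to $\Lambda_{4j+2}$. Since $G[U]$ is a subgraph of $\widehat G$, the slabs are pairwise anticomplete in $G$. For the same reason, every connected set of $G[U]$ that meets both $A$ and $B$ contains a crossing of every slab. The ends of a crossing are non-adjacent in $\widehat G$, so every crossing touches more than $Z$ columns.

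There are $R$ slabs with at most $x/R$ vertices each. Suppose that each of them has $Z$ pairwise anticomplete crossings. Together these are $RZ$ pairwise anticomplete induced paths, which form more than $RZ^2$ touching pairs with the at most $mq=16RZp$ columns. Order the columns by stage. By~\eqref{eq:ply}, Lemma~\ref{lem:few} applies and gives
\[
RZ^2\leq\Theta\,(RZ+16RZp),
\]
contrary to the choice of $Z$.

So some slab with at most $x/R$ vertices has no $Z$ pairwise anticomplete crossings. By Lemma~\ref{lem:kill}, Cop forces in $Z\cdot f(x/R)+1$ rounds that the support contains none of its crossings. Every component of the support then misses $A$ or misses $B$, and so has at most $15x/16$ vertices.
\end{proof}

\begin{lemma}\label{lem:rank}
We have $\rk(G)\leq2^{O(\log^{1-1/(2K)}n)}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:split} and (R3), for $1\leq x\leq n$,
\[
f(x)\leq f(15x/16)+m^{O(1)}+Z\cdot f(x/R).
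\]
The function $f$ is non-decreasing and vanishes below~1. Unrolling the first term gives
\[
f(x)\leq O(\log n)\cdot\bigl(m^{O(1)}+Z\cdot f(x/R)\bigr).
\]
We apply this inequality $\lfloor\log n/\log R\rfloor+1\leq\sqrt{\log n/\lambda}+1$ times. Each application multiplies the bound by $O(Z\log n)=2^{O(\lambda)}$, and $\log m=O(\sqrt{\lambda\log n})$. Therefore $f(n)\leq2^{O(\sqrt{\lambda\log n})}$, which is the claimed bound.
\end{proof}

Lemmas~\ref{lem:algo} and~\ref{lem:rank} prove Theorem~\ref{thm:alg} with $c_r:=2b^2$. An easy class excludes some grid and some Pohoata--Davies grid, and hence all large arrays. So Theorem~\ref{thm:alg} gives the second item of Theorem~\ref{thm:main}. A hard class contains all planar graphs or all induced minors of Pohoata--Davies grids. The first item thus follows from~\cite{GJS} and Lemma~\ref{lem:np}.

\begin{thebibliography}{99}
\small

\bibitem{AAKST} P.~Aboulker, I.~Adler, E.~J. Kim, N.~L.~D. Sintiari, and N.~Trotignon. On the tree-width of even-hole-free graphs. \emph{European J. Combin.}, 98, 2021.

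\bibitem{XII} B.~Alecu, M.~Chudnovsky, S.~Hajebi, and S.~Spirkl. Induced subgraphs and tree decompositions XII. Grid theorem for pinched graphs. Preprint, 2023.

\bibitem{Bonamy} M.~Bonamy, \'E.~Bonnet, H.~D\'epr\'es, L.~Esperet, C.~Geniet, C.~Hilaire, S.~Thomass\'e, and A.~Wesolek. Sparse graphs with bounded induced cycle packing number have logarithmic treewidth. \emph{J. Combin. Theory Ser. B}, 167:215--249, 2024.

\bibitem{BC} \'E.~Bonnet and Y.~Chang. Max Independent Set remains NP-hard when excluding a planar induced minor (and more). arXiv:2609.11285, 2026.

\bibitem{BDH} \'E.~Bonnet, B.~Duhamel, and R.~Hickingbotham. Excluding a forest induced minor. arXiv:2512.01857, 2025.

\bibitem{BHKM} \'E.~Bonnet, J.~Hodor, T.~Korhonen, and T.~Masa\v{r}\'ik. Treewidth is polynomial in maximum degree on weakly sparse graphs excluding a planar induced minor. arXiv:2312.07962, 2023.

\bibitem{BBCD} R.~Bourneuf, M.~Buci\'c, L.~Cook, and J.~Davies. On polynomial degree-boundedness. \emph{Advances in Combinatorics}, 2024.

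\bibitem{CC} C.~Chekuri and J.~Chuzhoy. Polynomial bounds for the grid-minor theorem. \emph{J. ACM}, 63(5), 2016.

\bibitem{CCEL} M.~Chudnovsky, J.~Codsi, A.~E~S, and D.~Lokshtanov. Induced-minor-closed classes have linear, square-root, or sub-polynomial tree-independence. arXiv:2607.12090, 2026.

\bibitem{CCFL} M.~Chudnovsky, J.~Codsi, D.~Fischer, and D.~Lokshtanov. Induced minors and subpolynomial treewidth. arXiv:2512.18835, 2025.

\bibitem{XVI} M.~Chudnovsky, S.~Hajebi, and S.~Spirkl. Induced subgraphs and tree decompositions XVI. Complete bipartite induced minors. \emph{J. Combin. Theory Ser. B}, 176:287--318, 2026.

\bibitem{CRT} M.~Chudnovsky, A.~Reinald, and S.~Thomass\'e. Forbidding anticomplete planar minors: induced Erd\H{o}s--P\'osa property and Maximum Independent Set in QP. arXiv:2607.09646, 2026.

\bibitem{CMPR} J.~Czy\.zewska, T.~Masa\v{r}\'ik, M.~Pilipczuk, and P.~Rz\k{a}\.zewski. What remains of the planar induced minor conjectures? arXiv:2611.09627, 2026.

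\bibitem{DMS} C.~Dallard, M.~Milani\v{c}, and K.~\v{S}torgel. Treewidth versus clique number. III. Tree-independence number of graphs with a forbidden structure. \emph{J. Combin. Theory Ser. B}, 167, 2024.

\bibitem{Davies} J.~Davies. Oberwolfach Report 1/2022.

\bibitem{Filtser} A.~Filtser. Scattering and sparse partitions, and their applications. In \emph{ICALP}, 2020.

\bibitem{GJS} M.~R. Garey, D.~S. Johnson, and L.~Stockmeyer. Some simplified NP-complete graph problems. \emph{Theoret. Comput. Sci.}, 1(3):237--267, 1976.

\bibitem{Gartland} P.~Gartland. \emph{Quasi-Polynomial Time Techniques for Independent Set and Beyond in Hereditary Graph Classes}. PhD thesis, University of California, Santa Barbara, 2023.

\bibitem{GL} P.~Gartland and D.~Lokshtanov. Independent set on $P_k$-free graphs in quasi-polynomial time. In \emph{FOCS}, 2020.

\bibitem{GLPPR} P.~Gartland, D.~Lokshtanov, M.~Pilipczuk, M.~Pilipczuk, and P.~Rz\k{a}\.zewski. Finding large induced sparse subgraphs in $C_{>t}$-free graphs in quasipolynomial time. In \emph{STOC}, 2021.

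\bibitem{GH} A.~Gir\~ao and Z.~Hunter. Induced subdivisions in $K_{s,s}$-free graphs with polynomial average degree. \emph{Int. Math. Res. Not.}, 2025.

\bibitem{HIMW} R.~Hickingbotham, F.~Illingworth, P.~Micek, and B.~Walczak. Asymptotic dimension of graphs excluding an induced or fat minor. arXiv:2610.22495, 2026.

\bibitem{IP} R.~Impagliazzo and R.~Paturi. On the complexity of $k$-SAT. \emph{J. Comput. System Sci.}, 62(2):367--375, 2001.

\bibitem{Korhonen} T.~Korhonen. Grid induced minor theorem for graphs of small degree. \emph{J. Combin. Theory Ser. B}, 160:206--214, 2023.

\bibitem{MPX} G.~L. Miller, R.~Peng, and S.~C. Xu. Parallel graph decompositions using random shifts. In \emph{SPAA}, 2013.

\bibitem{PPR} M.~Pilipczuk, M.~Pilipczuk, and P.~Rz\k{a}\.zewski. Quasi-polynomial-time algorithm for Independent Set in $P_t$-free graphs via shrinking the space of induced paths. In \emph{SOSA}, 2021.

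\bibitem{Pohoata} C.~Pohoata. Unavoidable induced subgraphs of large graphs. Senior thesis, Princeton University, 2014.

\bibitem{RS} N.~Robertson and P.~Seymour. Graph minors. V. Excluding a planar graph. \emph{J. Combin. Theory Ser. B}, 41(1):92--114, 1986.

\end{thebibliography}

\end{document}
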